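# The fractional Michael–Simon inequality on arbitrary hypersurfaces: the threshold n/(n+1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cabré, Cozzi and Csató proved a fractional Michael–Simon inequality on convex hypersurfaces of $\mathbb R^{n+1}$ and asked whether convexity can be dropped. Julin and Palatucci recently showed that the inequality of order $(s,p)$ fails for general hypersurfaces when $sp<n/(n+1)$. We prove that, for $1\le p<n/s$, it holds on all smooth boundaries with a universal constant if and only if $s\ge n/(n+1)$. We also determine exactly when the fractional Alexandrov–Fenchel inequality holds without convexity.

## 1. Introduction

Let $n\ge1$, $d=n+1$ and $0<\alpha<1$. Let $E\subset\mathbb R^d$ be an open set with smooth boundary $M$, outer normal $\nu$ and surface measure $\mu$. Its fractional mean curvature is
$$H(x)=\frac\alpha2\,\mathrm{p.v.}\int_{\mathbb R^d}\frac{\chi_{E^c}(y)-\chi_E(y)}{|y-x|^{d+\alpha}}\,dy .$$
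For bounded $E$ we have $H(x)=\int_M (y-x)\cdot\nu(y)\,|y-x|^{-d-\alpha}d\mu(y)$, and $\frac2\alpha H$ is the first variation of the fractional perimeter $P_\alpha(E)=\int_E\int_{E^c}|x-y|^{-d-\alpha}$; see [CRS] and [F+, Theorem 6.1].

For $0<s<1$ and $p\ge1$ with $\sigma:=sp<n$, put $p^*=np/(n-\sigma)$ and
$$\mathcal E(u)=\iint_{M\times M}\frac{|u(x)-u(y)|^p}{|x-y|^{n+\sigma}}\,d\mu\,d\mu+\int_M|H|^{\sigma/\alpha}|u|^p\,d\mu .$$
The fractional analogue of the Michael–Simon and Allard inequality is
$$\|u\|_{L^{p^*}(M)}^p\le C\,\mathcal E(u),\tag{MS}$$
with $C$ independent of $E$. For bounded $E$ and $u=1$ it becomes the fractional Alexandrov–Fenchel inequality
$$\mu(M)^{1-\sigma/n}\le C\int_M|H|^{\sigma/\alpha}\,d\mu .\tag{AF}$$

### Previous results

Cabré and Cozzi [CC] proved (MS) under a lower density bound on $M$, and Thompson [T] verified that bound when $H\equiv0$. Cabré, Cozzi and Csató [CCC] proved (MS) and (AF) for convex $E$, and left both open in the non-convex case. The problem is restated in [T] and [CR].

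Julin and Palatucci [JP] gave a counterexample for $s=\alpha$ and $sp<n/(n+1)$. Their sets have $H\ge0$ and violate (AF) whenever $\sigma<n/(n+1)$. To my knowledge, neither inequality was known to hold on general hypersurfaces for any choice of the parameters.

### New results

**Theorem 1.** Let $\frac n{n+1}\le\alpha<1$, $0<s<1$, $p\ge1$ and $sp<n$. Assume that $sp>\alpha$ or $(s,p)=(\alpha,1)$. Then (MS) holds with $C=C(n,\alpha,s,p)$ for every open set $E$ with smooth boundary and every compactly supported Lipschitz function $u$ on $M$.

**Theorem 2.** Let $0<\alpha<1$ and $0<\sigma<n$. Then (AF) holds for all bounded smooth $E$, with $C$ independent of $E$, if and only if $\sigma\ge\alpha\ge\frac n{n+1}$.

Together these settle the problem in the form stated in [T] and [JP].

**Corollary 3.** Let $s=\alpha$ and $1\le p<n/s$. Then (MS) holds on all smooth boundaries with a universal constant if and only if $s\ge\frac n{n+1}$.

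If $s$ and $\alpha$ are allowed to differ, one borderline case of (MS) is not decided here: $sp=\alpha\ge\frac n{n+1}$ with $p>1$.

### Method

We follow the scheme that Hurri-Syrjänen and Vähäkangas [HV] use in John domains:

1. prove a weak-type inequality by summing estimates on cubes with an exponent larger than one;
2. upgrade it by the fractional form of Maz'ya's truncation (see also [DIV]);
3. reach unbounded sets by exhaustion.

The pointwise lower bound on $H$ used in [CCC] is false without convexity. In the scheme above, a bound in measure is enough.

The local estimate is an area bound (Section 3). At scales of large energy it comes from the ellipticity of the stress tensor of $P_\alpha$, through a duality argument in the spirit of [Se] and [GRS]. At scales of bounded energy we use an entropy argument in place of the Reifenberg theory of [ENV]. Such theory was applied to stationary nonlocal minimal surfaces in [WWW]. Section 4 sums over cubes, Sections 5 and 6 prove Theorem 1, and Section 7 contains the counterexamples.

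Unless stated otherwise, $E$ is bounded. Constants $c,C$ depend only on $n,\alpha,s,p$ and on parameters already fixed. Balls are open, and $kB$ is the concentric dilate of $B$.

## 2. The extension and its first variation

Write $Z=(y,z)\in\mathbb R^d\times(0,\infty)$, $dm=z^{1-\alpha}dy\,dz$ and $\nabla=(\nabla',\partial_z)$. We identify $x$ with $(x,0)$ and write $B^+(x,r)$ for upper half-balls. Fix a smooth nonincreasing $\varphi$ with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. Let $\psi_r(y)=cr^{-d}\varphi(|y|/r)$ have integral one.

The Caffarelli–Silvestre extension of $\chi_E$ is
$$U(y,z)=c\int_E z^\alpha\big(|y-\xi|^2+z^2\big)^{-(d+\alpha)/2}\,d\xi .$$
It satisfies $\operatorname{div}(z^{1-\alpha}\nabla U)=0$ and $|\nabla U|\le C/z$. It minimizes $\int|\nabla U|^2dm$ among functions with trace $\chi_E$, and the minimum is $c_1P_\alpha(E)$ with $c_1=c_1(n,\alpha)$ [CS]. Put
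$$F(X)=\frac{2c_1}\alpha\int_MH\,X\cdot\nu\,d\mu .$$

Let $\mathbf X=(X,\xi)$ be a smooth compactly supported field on the closed half-space with $\xi(\cdot,0)=0$. Then (compare [MSW])
$$F(X(\cdot,0))=\int\Big[|\nabla U|^2\Big(\operatorname{div}\mathbf X+(1-\alpha)\frac\xi z\Big)-2D\mathbf X\nabla U\cdot\nabla U\Big]dm .\tag{2.1}$$
Indeed, move $U$ and $E$ by the flow of $\mathbf X$. The difference $\int|\nabla U_t|^2dm-c_1P_\alpha(E_t)$ is nonnegative and vanishes at $t=0$, so its derivative there is zero.

### The stress tensor

Define
$$e=\int_0^\infty|\nabla U|^2z^{1-\alpha}dz,\qquad A=\int_0^\infty\nabla'U\otimes\nabla'U\,z^{1-\alpha}dz,\qquad T=eI-2A .$$
Then $e\in L^1(\mathbb R^d)$ and $|T|\le Ce$. Heights $z\ge r$ contribute at most $Cr^{-\alpha}$ to $e$. Taking $\mathbf X=(X(y)\varphi(z/R),0)$ and letting $R\to\infty$ gives
$$F(X)=\int T:DX\,dy .\tag{2.2}$$
By mollification this holds for all compactly supported Lipschitz $X$.

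Taking $\mathbf X=(0,zW)$ in (2.1) gives
$$\int W\big(2|\nabla'U|^2-\alpha|\nabla U|^2\big)dm=\int z\big(2U_z\nabla W\cdot\nabla U-W_z|\nabla U|^2\big)dm .\tag{2.3}$$
For $W=\psi_r(x-y)\varphi(z/r)$ the right side is $O(r^{-\alpha})$, because $|\nabla U|\le C/z$. Hence $2\operatorname{tr}A*\psi_r\le\alpha\,e*\psi_r+Cr^{-\alpha}$. Since $A\ge0$, we obtain the ellipticity estimate
$$\big((1-\alpha)\,e*\psi_r-Cr^{-\alpha}\big)I\le T*\psi_r\le(e*\psi_r)I .\tag{2.4}$$

### Monotonicity

For $x\in\mathbb R^d$ define the scale-invariant quantities
$$\Phi(x,r)=r^{\alpha-d}\int\varphi\Big(\frac{|Z-x|}r\Big)|\nabla U|^2dm,\qquad \mathcal D(x,r)=\int_{B^+(x,r/2)}\frac{|(Z-x)\cdot\nabla U|^2}{|Z-x|^{d+2-\alpha}}\,dm,$$
$$f(x,r)=r^{\alpha-d}\sup\{|F(X)|:\ \operatorname{Lip}X\le1,\ X=0\text{ outside }B(x,r)\}.$$
Both $r^{d-\alpha}\Phi$ and $r^{d-\alpha}f$ are nondecreasing in $r$. Using the field $(X(y)\varphi(z/r),0)$ in (2.1) shows that
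$$f(x,r)\le C\Phi(x,4r).\tag{2.5}$$

Now take $\mathbf X=\varphi(|Z-x|/r)(Z-x)$, and let $X_{x,r}$ be its trace on $\{z=0\}$. Then $X_{x,r}(x)=0$ and $\operatorname{Lip}X_{x,r}\le C$. Formula (2.1) becomes the monotonicity formula of [CRS] with a curvature term:
$$r\partial_r\Phi(x,r)=2r^{\alpha-d-1}\int\Big|\varphi'\Big(\frac{|Z-x|}r\Big)\Big|\frac{|(Z-x)\cdot\nabla U|^2}{|Z-x|}\,dm-r^{\alpha-d}F(X_{x,r}).\tag{2.6}$$
Integrating it gives, for $r\le t$,
$$\Phi(x,r)\le\Phi(x,t)+C\int_r^tf(x,\tau)\frac{d\tau}\tau,\qquad \mathcal D(x,t)\le C\Phi(x,t)+C\int_0^tf(x,\tau)\frac{d\tau}\tau .\tag{2.7}$$

For $N\ge0$ and $0<r\le1$ put
$$\Psi^N(x,r)=r^\alpha\max\Big\{N,\ \sup_{r\le t\le1}t^{-\alpha}\Phi(x,t)\Big\}.$$
Then $r^{-\alpha}\Psi^N$ is nonincreasing and $r^{d-\alpha}\Psi^N$ is nondecreasing in $r$. By (2.7),
$$\Psi^N(x,r')\le\Psi^N(x,r)+Cf(x,r)\qquad(r/2\le r'\le r).\tag{2.8}$$

**Lemma 2.1.** There are constants $\Phi_*,c,C,K>0$ with the following properties.

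(a) $\liminf_{r\to0}\Phi(x,r)\ge\Phi_*$ for every $x\in M$.

(b) $\Phi(x,1)\le CL^{1-\alpha}\mu(B(x,L))+CL^{-\alpha}$ for every $L\ge2$.

(c) If $\Phi(x,r)\ge\Phi_*/2$, then $\int_{B^+(x,Kr)}|\nabla'U|^2dm\ge cr^{d-\alpha}$.

*Proof.* (a) The blow-ups of $U$ at $x$ converge locally smoothly in $\{z>0\}$ to the extension of a half-space. Apply Fatou's lemma.

(b) Let $o_k(y)\le1$ be the mean of $|\chi_E-\chi_E(y)|$ over $B(y,2^k)$. The Poisson formula gives
$$z|\nabla U(y,z)|\le C\sum_{2^k\ge z}(2^{-k}z)^\alpha o_k(y).$$
By Cauchy–Schwarz, the square of this sum is at most $C\sum_{2^k\ge z}(2^{-k}z)^{3\alpha/2}o_k(y)$. Thus $e\le C\sum_k2^{-k\alpha}o_k$. Use $\int_{B(x,1)}o_k\le2^k\mu(B(x,L))$ when $2^k\le L/2$, and $o_k\le1$ otherwise.

(c) Let $x=0$ and $r=1$. Take $W=\varphi(|Z|/2)$ in (2.3). Since $|W_z|\le Cz$,
$$\Phi(0,1)\le C\int_{B^+(0,2)}\big(|\nabla'U|^2+z^2U_z^2\big)dm .$$
The region $z<\delta$ contributes at most $C\delta^{2-\alpha}$ to the second term. For $\delta\le z\le2$ and $R\ge4$, the equation gives
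$$z^{1-\alpha}U_z(y,z)=R^{1-\alpha}U_z(y,R)+\int_z^Rt^{1-\alpha}\Delta_yU(y,t)\,dt .$$
The first term on the right is $O(R^{-\alpha})$. The components of $\nabla'U$ solve the same equation as $U$, so interior estimates control the second term. Therefore
$$\Phi(0,1)\le C\delta^{2-\alpha}+CR^{-2\alpha}+C_{\delta,R}\int_{B^+(0,2R)}|\nabla'U|^2dm .$$
Choose $\delta$ small and $R$ large. ∎

## 3. An area bound

**Lemma 3.1.** Let $G\subset M$ be a Borel set with $\operatorname{diam}G\le t/4$. Suppose that $\Phi(x,r)\ge\Phi_*/2$ and $\mathcal D(x,t)\le\Lambda$ for all $x\in G$ and $r\le t$. Then $\mu(G)\le C\exp(C\Lambda)\,t^n$.

*Proof.* We may assume that $t=1$, that $G$ is compact and that $\mu(G)>0$. Let $\pi=\mu|_G/\mu(G)$. Let $\gamma_\tau$ be the Gaussian density on $\mathbb R^d$ with covariance $\tau I$, and put $p_\tau=\pi*\gamma_\tau$.

Let $\Sigma_\tau(y)$ be the covariance matrix of the probability measure
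$$d\pi_{y,\tau}(x)=\gamma_\tau(y-x)\,d\pi(x)/p_\tau(y).$$
Let $\ell_\tau(y)$ be its least eigenvalue, and put $b(\tau)=\tau^{-1}\int\ell_\tau p_\tau\,dy$. With $\tau_0=1/16$, we claim that
$$\int_0^{\tau_0}b(\tau)\frac{d\tau}\tau\le C\Lambda .\tag{3.1}$$

Let $\tau=r^2\le\tau_0$, and choose measurably a point $y^*\in G$ nearest to $y$. A second moment dominates the variance, so for each $Z$,
$$\int|(Z-x)\cdot\nabla U(Z)|^2d\pi_{y,\tau}(x)\ge\ell_\tau(y)|\nabla'U(Z)|^2.$$
Integrate over $B^+(y^*,r)$ and use Lemma 2.1(c) at radius $r/K$:
$$c\,r^{d-\alpha}\ell_\tau(y)\le\int\int_{B^+(y^*,r)}|(Z-x)\cdot\nabla U|^2dm\,d\pi_{y,\tau}(x).$$
In this integral $|Z-x|<\min\{\frac12,\,r+2|y-x|\}$. Multiplying by $p_\tau(y)$ and integrating in $y$ therefore gives
$$b(r^2)\le Cr^{\alpha-d-2}\int\int_{B^+(x,1/2)}\exp\Big(-\frac{c|Z-x|^2}{r^2}\Big)|(Z-x)\cdot\nabla U|^2dm\,d\pi(x).$$
Integration against $dr/r$ proves (3.1).

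Let $h(\tau)=-\int p_\tau\log p_\tau$ and $J(\tau)=\int|\nabla p_\tau|^2/p_\tau$. We use the classical identities of de Bruijn and McKean (see [V]):
$$h'=\tfrac12J,\qquad J'=-\int|D^2\log p_\tau|^2p_\tau .$$
Since $D^2\log p_\tau=\tau^{-2}\Sigma_\tau-\tau^{-1}I$, we have
$$-J'\ge\tau^{-2}\int(1-\ell_\tau/\tau)^2p_\tau\ge\tau^{-2}(1-2b(\tau)).$$
Integrate twice. Using $J(\tau_0)\ge0$, $h(\tau_0)\le C$ and (3.1), we get
$$h(\tau)\le\tfrac12\log\tau+C+C\Lambda .$$
On the other hand, $M$ is smooth and compact. So for all sufficiently small $\tau$ we have $p_\tau\le C\tau^{-1/2}/\mu(G)$, with $C$ depending only on $n$. Hence $h(\tau)\ge\frac12\log\tau+\log\mu(G)-C$. Comparing the two bounds proves the lemma. ∎

For large energy we need the correct power in place of the exponential. We use the following known result.

**Pucci estimate** ([CaC], and [Es] for $k=d$). Let $\mathcal P(S)=\min\{B:S\mid(1-\alpha)I\le B\le I\}$ and $d\le k<\infty$. For $g\in C_c^\infty(B(0,1))$, the solution of $\mathcal P(D^2\phi)=g$ in $B(0,1)$ with zero boundary values is $C^2$ in the interior, and $\|\phi\|_{W^{2,k}(B(0,1/2))}\le C(d,\alpha,k)\|g\|_{L^k}$.

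**Proposition 3.2.** Let $\alpha\ge n/d$ and $\beta>0$. There are $\varepsilon,C>0$, depending only on $n,\alpha,\beta$, with the following property. Let $N\ge1$, and let $G\subset M$ be a Borel set with $\operatorname{diam}G\le\frac1{100}$. Suppose that
$$\Phi(x,1)\le N,\qquad f(x,r)\le\varepsilon r^\beta\Psi^N(x,r)\qquad(x\in G,\ 0<r\le1).\tag{3.2}$$
Then $\mu(G)\le CN^{1/\alpha}$.

*Proof.* We will choose $\delta<\frac1{100}$ small, then $\Lambda\ge1$ large, then $\varepsilon$ small. Until then, dependence on these parameters is shown by subscripts. We may assume that $0\in G$ and, replacing $N$ by $100\Lambda N$, that $N\ge100\Lambda$. Write $\Psi=\Psi^N$. For $x\in G$ put
$$\tau(x)=\sup\big(\{0\}\cup\{r\in(0,1]:\Psi(x,r)\le\Lambda\}\big)\le\tfrac1{100}.$$
Let $\Omega=B(0,\frac1{10})$ and $\Omega'=B(0,\frac1{20})$. For $0<\eta<\frac1{100}$ define
$$\rho_0(y)=\inf_{x\in G}\big(|y-x|+\tau(x)\big),\qquad\rho=\rho_0+\eta .$$
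The function $\rho$ is $1$-Lipschitz. It satisfies $\rho<\frac18$ on $\Omega$ and $\rho\ge\frac1{25}$ outside $\Omega'$.

*Step 1: reduction.* We show that it suffices to prove, uniformly in $\eta$,
$$\int_\Omega\rho^{-1}dy\le C_\delta N^{1/\alpha}.\tag{3.3}$$
Iterating (2.8) and using (3.2) gives $\Psi(x,r)\le2\Lambda$ for $r\le\tau(x)$. Hence $\int_0^{\tau(x)}f(x,r)\,dr/r\le C\varepsilon\Lambda$. For small $\varepsilon$, (2.7) and Lemma 2.1(a) give $\Phi(x,r)\ge\Phi_*/2$ and $\mathcal D(x,r)\le C\Lambda$ for $r\le\tau(x)$. By Lemma 3.1, the set $\{\tau>t/2\}$ has measure at most $C_\Lambda t^n$ in each ball of radius $t$.

For dyadic $t\le\frac1{64}$, let $K_t$ be the size of a maximal $t$-separated subset of $\{\tau\le t\}$. The balls of radius $t/2$ about its points are disjoint and lie in $\Omega\cap\{\rho_0\le2t\}$. Thus
$$\sum_tt^nK_t\le C\sum_tt^{-1}|\Omega\cap\{\rho_0\le2t\}|\le C\int_\Omega\rho_0^{-1}.$$
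By (3.3) and monotone convergence, this is at most $C_\delta N^{1/\alpha}$. In particular $t^nK_t\to0$, so $\mu\{\tau=0\}=0$. Also $\mu\{t/2<\tau\le t\}\le C_\Lambda t^nK_t$. Summing over $t$ gives the proposition.

*Step 2: a maximal function.* Put $q=1/\alpha$ and
$$\tilde e(y)=(e*\psi_{\delta\rho(y)})(y),\qquad\tilde T(y)=(T*\psi_{\delta\rho(y)})(y).$$
For $y\in\Omega$ put
$$V(y)=N+\sup_{\delta\rho(y)\le t\le1/8}t^{-d}\int_{B(y,t)}e .$$
The function $V$ is bounded because $\rho\ge\eta$. Also $\int_{B(0,1/3)}e\le\Phi(0,1)+C\le CN$.

For $y\in\Omega$ choose $x_y\in G$ with $|y-x_y|+\tau(x_y)<\rho(y)$. If $\rho(y)\le t\le\frac1{16}$, then $t^{-\alpha}\Phi(x_y,t)\le t^{-d}\int_{B(y,2t)}e$. If $\frac1{16}\le t\le1$, then $t^{-\alpha}\Phi(x_y,t)\le CN$. Since $\Psi(x_y,\rho(y))>\Lambda$, we conclude that
$$\Psi(x_y,r)\le Cr^\alpha V(y)\quad(\rho(y)\le r\le1),\qquad\Lambda\rho^{-\alpha}\le CV\ \text{ on }\Omega.\tag{3.4}$$

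Let $y\in\Omega$, $\delta\rho(y)\le t\le\frac18$ and $\xi\in B(y,t)$. The ball $B(\xi,\delta\rho(\xi)/4)$ lies in $B(y,2t)\cap B(0,\frac14)$. For $y'$ in this ball, $\psi_{\delta\rho(y')}(y'-\xi)\ge c(\delta\rho(\xi))^{-d}$. By Fubini's theorem,
$$\int_{B(y,t)}e\le C\int_{B(y,2t)\cap B(0,1/4)}\tilde e.$$
On $B(0,\frac14)\setminus\Omega'$ we have $\tilde e\le C_\delta N$. The maximal theorem now gives
$$\|V\|_{L^q(\Omega)}\le C\|\tilde e\|_{L^q(\Omega')}+C_\delta N .\tag{3.5}$$

*Step 3: duality.* The conjugate exponent $q'=1/(1-\alpha)$ is at least $d$, because $\alpha\ge n/d$. Let $0\le g\in C_c^\infty(\Omega')$ with $\|g\|_{q'}=1$. Take $\phi$ from the Pucci estimate and put $X=\nabla\phi$. Let $W$ be the Hardy–Littlewood maximal function of $|DX|\chi_{B(0,1/2)}$, so that $\|W\|_{q'}\le C$. Fix a cutoff $0\le\zeta\in C_c^\infty(B(0,\frac1{15}))$ equal to $1$ on $\Omega'$.

Let $b=C(\delta\rho)^{-\alpha}/\alpha$, with $C$ from (2.4). Then
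$$(1-\alpha)(\tilde e+b)I\le\tilde T+bI\le(\tilde e+b)I.$$
It follows that $(\tilde T+bI):D^2\phi\ge(\tilde e+b)g\ge\tilde eg$. With (3.4) this gives
$$\int\tilde e\,g\le\int\zeta\,\tilde T:DX+\frac{C_\delta}\Lambda\int_\Omega VW .\tag{3.6}$$

Write $X^t=X*\psi_t$ and $Y(y)=\zeta(y)X^{\delta\rho(y)}(y)$. Almost everywhere,
$$DY(y)=X^{\delta\rho(y)}(y)\otimes\nabla\zeta(y)+\zeta(y)\int DX(y+\delta\rho(y)h)\,\big(I+\delta h\otimes\nabla\rho(y)\big)\psi_1(h)\,dh .$$
The first term is bounded by $C_\delta$, since $\rho\ge\frac1{25}$ where $\nabla\zeta\neq0$. In the second term, substitute $\xi=y+\delta\rho(y)h$. When $|y-\xi|<2\delta\rho(\xi)$, we have $|\rho(y)/\rho(\xi)-1|\le2\delta$ and $|\zeta(y)-\zeta(\xi)|\le C\delta$. So the second term equals
$$\int\zeta(\xi)DX(\xi)\psi_{\delta\rho(\xi)}(\xi-y)\,d\xi+O\Big(\delta\int_\Omega|DX(\xi)|\frac{\chi_{\{|y-\xi|<2\delta\rho(\xi)\}}}{(\delta\rho(\xi))^d}\,d\xi\Big).$$
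Insert this in (2.2) to obtain
$$\int\zeta\,\tilde T:DX\le F(Y)+C_\delta N+C\delta\int_\Omega VW .\tag{3.7}$$

*Step 4: the term $F(Y)$.* For $j\ge3$ let $Y_j=\zeta X^{\delta\max(\rho,2^{-j})}$. Then $Y_j=Y$ for large $j$. Also $Y_3=\zeta X^{\delta/8}$, so $|F(Y_3)|\le C_\delta N$.

Let $r=2^{-j}$. The difference $Y_{j+1}-Y_j$ vanishes outside $\Omega\cap\{\rho<r\}$. On that set it involves only mollification radii in $[\delta r/2,\delta r]$. Split it by a partition of unity with gradients $O(1/r)$, subordinate to balls $B$ of radius $r$ that are centered in $\Omega$ and have bounded overlap.

We have $|\partial_tX^t|+|DX^t|\le Ct^{-d}\int_{B(\cdot,t)}|DX|$. So the piece $Y_B$ belonging to $B$ satisfies $\operatorname{Lip}Y_B\le C_\delta W(y)$ for every $y\in B\cap\Omega$. If $Y_B\ne0$, then $\rho(y)<3r$ and $B\subset B(x_y,5r)$. By (3.2) and (3.4),
$$|F(Y_B)|\le C_\delta\,\varepsilon\,r^{d+\beta}V(y)W(y).$$
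Average over $y\in B\cap\Omega$, and sum over $B$ and $j$:
$$|F(Y)|\le C_\delta N+C_\delta\varepsilon\int_\Omega VW .\tag{3.8}$$

Combine (3.5)–(3.8) and take the supremum over $g$:
$$\|V\|_{L^q(\Omega)}\le C_\delta N+\big(C\delta+C_\delta/\Lambda+C_\delta\varepsilon\big)\|V\|_{L^q(\Omega)} .$$
Choose $\delta$, $\Lambda$ and $\varepsilon$, in this order, so that the bracket is at most $\frac12$. Then $\|V\|_{L^q(\Omega)}\le C_\delta N$. Since $\rho^{-1}\le CV^q$ by (3.4), this proves (3.3). ∎

## 4. Summation over cubes

In Sections 4–6 we assume $\alpha\ge n/d$. Put $c_0=\Phi_*/(2\cdot16^d)$.

**Proposition 4.1.** There are $\varepsilon_0,C>0$ with the following property. Let $G\subset M$ be a Borel set and $\lambda$ a finite measure on $\mathbb R^d$, with total mass $\|\lambda\|$. Suppose that every $x\in G$ satisfies $\Phi(x,1)<c_0$, $\mu(B(x,2))\le1$, and
$$|F(X)|\le\operatorname{Lip}X\,\Big(\int_{B(x,3r)}|y-y_0|\,d\lambda(y)+\varepsilon_0r^d\Big)\tag{4.1}$$
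whenever $0<r\le1$, $y_0\in\mathbb R^d$, and $X$ vanishes at $y_0$ and outside $B(x,r)$. Then $\mu(G)\le C\|\lambda\|$.

*Proof.* Cover $\mathbb R^d$ by unit balls $B$ such that the balls $4B$ have bounded overlap. It suffices to treat $G\cap B$ with the measure $\lambda|_{4B}$. Since $\mu(G\cap B)\le1$, we may assume that $\|\lambda\|\le1$. For $x\in G$ put
$$\omega(x,r)=\min_{y_0}\frac1r\int_{B(x,3r)}|y-y_0|\,d\lambda(y),\qquad k(x,r)=r^{\alpha-n}\omega(x,r)+\varepsilon_0r^\alpha .$$
The quantity $\omega$ ignores mass concentrated at one point, which makes its powers summable over all scales. A related separation of concentrated and spread-out mass appears in [ASW].

*Step 1: a concentrated force is harmless.* We claim that
$$f(x,r/8)\le C\kappa^{n-\alpha}\Phi(x,r)+C\kappa^{-1}k(x,r)\qquad(0<\kappa,r\le1).\tag{4.2}$$
Let $y_0$ attain the minimum in $\omega(x,r)$. Let $X$ be $1$-Lipschitz and vanish outside $B(x,r/8)$. If $y_0\notin B(x,r/8)$, then (4.1) applies directly.

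Otherwise put $t=\kappa r/16$ and $X'=X(y_0)\varphi(|\cdot-y_0|/t)$. Then $\operatorname{Lip}X'\le C/\kappa$, and (4.1) gives
$$r^{\alpha-d}|F(X-X')|\le Ck(x,r)/\kappa.$$
Estimate (4.1) also applies to the fields $X_{y_0,\tau}$ for $\tau\le r/4$. So (2.6) yields
$$\Phi(y_0,4t)\le\Phi(y_0,r/4)+C\kappa^{\alpha-d}k(x,r)\le C\Phi(x,r)+C\kappa^{\alpha-d}k(x,r).$$
By (2.5), $r^{\alpha-d}|F(X')|\le C\kappa^{n-\alpha}\Phi(y_0,4t)$. This proves (4.2).

*Step 2: a stopping scale.* Fix $\eta>0$ such that
$$q:=\frac n{(n-\alpha)(1+\eta)}\in(1,2].$$
For $j\ge0$ put $r_j=2^{-j}$, $\Psi_j=\Psi^0(x,r_j)$ and $a_j=r_j^{n-\alpha}\Psi_j$. From (2.6) and (4.1) with $y_0=x$ we get $\Phi(x,r)\le Cr^{\alpha-n}$. Hence $a_j\le C$.

Call $j$ *good* for $x$ if
$$\Psi_j\ge c_0\qquad\text{and}\qquad\omega(x,r_j)\le\varepsilon_0a_j^{1+\eta}.$$
The index $0$ is not good. For $\mu$-a.e. $x$ we have $\lambda(B(x,r))=O(r^n)$ as $r\to0$. For such $x$, all large $j$ are good, by Lemma 2.1(a) and $q>1$. Let $J=J(x)$ be the largest index that is not good.

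For $j>J$ we have $k(x,r_j)\le\vartheta_j\Psi_j$, where
$$\vartheta_j=\varepsilon_0(a_j^\eta+r_j^\alpha/c_0)\le C\varepsilon_0.$$
Use (4.2) with $\kappa=\vartheta_j^{1/(d-\alpha)}$, and then (2.8). With $\gamma=\frac{n-\alpha}{d-\alpha}$, this gives
$$f(x,r_{j+3})\le C\vartheta_j^\gamma\Psi_{j+3},\qquad\Psi_{j+4}\le(1+C\vartheta_j^\gamma)\Psi_{j+3}.\tag{4.3}$$
If $\varepsilon_0$ is small, then $a_{i+1}\le2^{-(n-\alpha)/2}a_i$ for $i\ge J+4$. Therefore $\vartheta_j^\gamma\le C\varepsilon_0^\gamma2^{-\beta(j-J)}$ for some $\beta=\beta(n,\alpha)>0$. Inserting this in (4.3) gives
$$f(x,r)\le C\varepsilon_0^\gamma(r/r_{J+4})^\beta\,\Psi^0(x,r)\qquad(r\le r_{J+4}).\tag{4.4}$$

Now fix $\varepsilon_0$ so small that $C\varepsilon_0^\gamma$ in (4.4) is at most the $\varepsilon$ of Proposition 3.2, and that the product of the factors $1+C\vartheta_j^\gamma$ is at most $2$. Then
$$\Phi_*\le\liminf_i\Psi_i\le2\Psi_{J+4}\le2\cdot16^d\,\Psi_J .$$
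So $\Psi_J\ge c_0$. Since $J$ is not good,
$$\omega(x,r_J)>\varepsilon_0a_J^{1+\eta}.\tag{4.5}$$

*Step 3: one cube.* Let $Q$ be a dyadic cube of side $\ell\le1$, and let $Q^*$ be its $3\ell$-neighborhood. Put
$$G_Q=\{x\in G\cap Q:r_{J(x)}=\ell\},\qquad\omega_Q=\min_{y_0}\frac1\ell\int_{Q^*}|y-y_0|\,d\lambda .$$
Suppose that $G_Q\neq\emptyset$. By (4.5) and $\Psi_J\ge c_0$, the number $N=C\ell^{\alpha-n}\omega_Q^{1/(1+\eta)}$ is at least $\max\{1,\Psi_{J+4}\}$ at every point of $G_Q$, for a suitable $C$.

Dilate by $16/\ell$. Then (4.4) implies (3.2) on the dilate of $G_Q$. Split this set into boundedly many pieces of diameter at most $\frac1{100}$ and apply Proposition 3.2:
$$\mu(G_Q)\le C\ell^nN^{1/\alpha}\le C\ell^nN^{n/(n-\alpha)}=C\omega_Q^q .$$
The second inequality uses $\alpha\ge n/d$ again.

*Step 4: the sum.* It remains to prove that $\sum_Q\omega_Q^q\le C\|\lambda\|^q$. By the one-third trick, each $Q^*$ lies in a cube $P$ of comparable size from one of finitely many shifted dyadic lattices. Each $P$ is used boundedly many times. We have $\omega_Q\le C\lambda(P)$. Averaging over $y_0\in P$ with respect to $\lambda$ then gives, when $\lambda(P)>0$,
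$$\omega_Q^q\le C\lambda(P)^{q-2}\iint_{P\times P}\frac{|y-y'|}{\ell(P)}\,d\lambda\,d\lambda .$$

Fix one lattice. For $y\ne y'$, let $P(y,y')$ be its smallest cube containing both points; pairs with no such cube contribute nothing. Since $q\le2$, the sum over the lattice is at most
$$C\iint_{y\ne y'}\lambda(P(y,y'))^{q-2}\,d\lambda\,d\lambda.$$
The cubes containing $y$ are nested, so $\lambda\{y':\lambda(P(y,y'))\le t\}\le t$. The inner integral is therefore at most $\int_0^{\|\lambda\|}t^{q-2}dt=C\|\lambda\|^{q-1}$. Thus $\mu(G)\le C\|\lambda\|^q\le C\|\lambda\|$. ∎

## 5. A commutator estimate

The energy $\mathcal E(u)$ does not see the curvature on the set where $u=0$. The next lemma compensates for this.

**Lemma 5.1.** Let $w:M\to[0,1]$ be Lipschitz, and put $g_w(x)=\int_M|w(x)-w(y)|\,|x-y|^{-n-\alpha}d\mu(y)$. If $X$ is Lipschitz and vanishes outside a ball $B$ of radius $r$, then
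$$\Big|\int_MwH\,X\cdot\nu\,d\mu\Big|\le C\int_M|X|g_w\,d\mu+Cr^{1-\alpha}\operatorname{Lip}X\int_{2B}w\,d\mu .$$

*Proof.* Let $b(h)=h(|h|^2+\varepsilon^2)^{-(d+\alpha)/2}$. This is an odd gradient field, with $|b|\le|h|^{-n-\alpha}$ and $|Db|\le C|h|^{-d-\alpha}$. With $b=b(y-x)$, define
$$K(x,y)=(b\cdot\nu(y))\,\nu(x)+(b\cdot\nu(x))\,\nu(y)-(\nu(x)\cdot\nu(y))\,b .$$
This kernel is modeled on Whittaker's form of the force between two current elements. It satisfies $K(y,x)=-K(x,y)$.

Since $Db$ is symmetric, the divergence theorem shows that the last two terms of $K$ cancel after integration in $y$. So $\int K(x,y)\,d\mu(y)\to H(x)\nu(x)$ uniformly as $\varepsilon\to0$. It suffices to bound
$$I=\iint w(x)X(x)\cdot K(x,y)\,d\mu\,d\mu$$
uniformly in $\varepsilon$.

Let $\zeta$ be a cutoff equal to $1$ on $B$ and to $0$ outside $2B$, with $|\nabla\zeta|\le C/r$. Write $1=\zeta(y)+(1-\zeta(y))$ and use antisymmetry in the first part. This gives
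$$I=\frac12\iint\zeta(x)\big(w(x)-w(y)\big)X(y)\cdot K\,d\mu\,d\mu+\int\zeta(x)w(x)\int Y_x(y)\cdot K(x,y)\,d\mu(y)\,d\mu(x),$$
where
$$Y_x(y)=\tfrac12\zeta(y)\big(X(x)-X(y)\big)+(1-\zeta(y))X(x).$$
The first term is at most $C\int|X|g_w\,d\mu$ in absolute value.

For the second, note that $Y_x(x)=0$. Hence $|Y_x(y)|\le C\min\{|y-x|,r\}\operatorname{Lip}X$, and $|DY_x|\le C\chi_{2B}\operatorname{Lip}X$. The inner integrand is linear in $\nu(y)$. By the divergence theorem, the inner integral is bounded by
$$C\int_{\mathbb R^d}\Big(\frac{|DY_x(y)|}{|y-x|^{d-1+\alpha}}+\frac{|Y_x(y)|}{|y-x|^{d+\alpha}}\Big)dy\le Cr^{1-\alpha}\operatorname{Lip}X .\qquad∎$$

## 6. Proof of Theorem 1

Using Lemma 2.1(b), fix $L\ge10$ and then a small $\theta\le2^{-n}$ such that $\mu(B(x,L-1))\le2^n\theta$ implies $\Phi(x,1)<c_0$. For $x\in M$ define the first scale of low density:
$$\varrho(x)=\inf\{r>0:\mu(B(x,Lr))\le\theta r^n\}.$$
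Since $M$ is smooth and compact and $\theta$ is small, $\inf_M\varrho>0$.

**Proposition 6.1 (weak Hardy inequality).** Under the assumptions of Theorem 1, with $E$ bounded, every Lipschitz function $u\ge0$ satisfies
$$\mathcal A:=\sup_{t,R>0}t^pR^{-\sigma}\mu\{u>t,\ \varrho\le R\}\le C\,\mathcal E(u).$$

*Proof.* Write $\mathcal E=\mathcal E(u)$. We will show that, for every $\varepsilon>0$,
$$\mu\{u>2,\ 1<\varrho\le2\}\le C_\varepsilon\mathcal E+\varepsilon\mathcal A .\tag{6.1}$$
The quantities $\mathcal A$ and $\mathcal E$ scale alike under dilation of $E$ and under multiplication of $u$ by a constant. So rescaling (6.1) and summing over dyadic ranges of $\varrho$ gives $\mathcal A\le C(C_\varepsilon\mathcal E+\varepsilon\mathcal A)$. Since $\mathcal A<\infty$, the proposition follows.

Put $v=\min(u,1)$ and
$$g(x)=\int_M\frac{|u(x)-u(y)|^p}{|x-y|^{n+\sigma}}\,d\mu(y).$$
Let $\varepsilon_1>0$ be a small constant, independent of $\varepsilon$. Choose a maximal $2$-separated set $x_1,\dots,x_K$ in $\{u>2,\ 1<\varrho\le2,\ g\le\varepsilon_1\}$. By the definition of $\varrho$,
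$$\mu(B(x_k,1))\ge\theta L^{-n},\qquad\mu(B(x_k,L))\le2^n\theta\le1 .$$
So the left side of (6.1) is at most $K+\mathcal E/\varepsilon_1$.

Let $G_0=\{u>1\}\cap\bigcup_kB(x_k,1)$. Since $\mu(B(x_k,1)\cap\{u\le1\})\le g(x_k)\le\varepsilon_1$, we have $\mu(G_0)\ge cK$. It therefore suffices to prove that, for every $\varepsilon>0$,
$$\mu(G_0)\le C_\varepsilon\mathcal E+\varepsilon(\mathcal A+K).\tag{6.2}$$
Every $x\in G_0$ satisfies $\Phi(x,1)<c_0$ and $\mu(B(x,2))\le1$.

**Case 1: $(s,p)=(\alpha,1)$.** Let $G=G_0\cap\{g\le\varepsilon_1\}$ and $w=1-v$. Then $g_w\le g$. For $x\in G$ we have $w(x)=0$, so $\int_{B(x,2r)}w\,d\mu\le(2r)^{n+\alpha}\varepsilon_1$.

Write $H=vH+wH$ and apply Lemma 5.1 to the second part. For small $\varepsilon_1$ we obtain (4.1) with $\lambda=C(v|H|+g)\mu$. Proposition 4.1 gives $\mu(G)\le C\mathcal E$. Since $\mu(G_0\setminus G)\le\mathcal E/\varepsilon_1$, this proves (6.2).

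**Case 2: $\sigma>\alpha$.** We cover the compact set
$$\Sigma=\{y\in M:u(y)\le\tfrac14\}\cap\bigcup_k\overline{B(x_k,2)}$$
by balls and cut these balls out.

*The balls.* Put $\beta=(\sigma-\alpha)/(2p)$, and let $v_B$ denote the $\mu$-average of $v$ over $B$. If $y\in\Sigma$ and $r\in\{4,8\}$, then $B(x_k,1)\subset B(y,r)\subset B(x_k,10)$ for some $k$. Since $g(x_k)\le\varepsilon_1$ is small, $v_{B(y,r)}\ge\frac34$.

Let $r(y)$ be the largest dyadic $r\le8$ with
$$v_{B(y,r)}<\tfrac12+\tfrac14(r/8)^\beta.$$
It exists by continuity of $v$, and $r(y)\le2$. For each dyadic $r$, choose a maximal $r/4$-separated subset of $\{y\in\Sigma:r(y)=r\}$. By compactness, finitely many of the chosen points $y_i$ give balls $B_i=B(y_i,r_i)$, with $r_i=r(y_i)$, such that the balls $\frac14B_i$ cover $\Sigma$. The balls $2B_i$ of any one radius have bounded overlap, and
$$v_{2B_i}\ge\tfrac12,\qquad v_{4B_i}-v_{B_i}\ge cr_i^\beta .\tag{6.3}$$

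*Their cost.* Put $w_i=r_i^{-\alpha}\mu(B_i)$ and let $0<\tau<1/L$. If $\mu(4B_i)>\theta(\tau r_i)^n$, then (6.3) and Jensen's inequality give
$$r_i^{\beta p}\le\frac{C_\tau r_i^\sigma}{\mu(B_i)}\int_{B_i}g\,d\mu,\qquad\text{so}\qquad w_i\le C_\tau r_i^{(\sigma-\alpha)/2}\int_{B_i}g\,d\mu .$$
Otherwise $\varrho\le\tau r_i$ on $M\cap2B_i$, and (6.3) gives $\mu(B_i)\le4\mu(2B_i\cap\{u>\frac14\})$. The balls of this second kind with a given radius $r$ therefore contribute at most $Cr^{-\alpha}(\tau r)^\sigma\mathcal A$ to $\sum_iw_i$. Summing over dyadic $r\le2$,
$$\sum_iw_i\le C_\tau\mathcal E+C\tau^\sigma\mathcal A .\tag{6.4}$$

*Cutting them out.* We use a Lipschitz version of the partition of unity in [HP]. Order the balls by decreasing radius, and put
$$\zeta_i=\varphi(2|\cdot-y_i|/r_i),\qquad\xi_i=\max_{k\le i}\zeta_k-\max_{k<i}\zeta_k,$$
where an empty maximum is $0$. Then $\xi_i$ vanishes outside $\frac12B_i$ and $\operatorname{Lip}\xi_i\le C/r_i$. Also $0\le\sum_i\xi_i\le1$, and $\sum_i\xi_i=1$ on $\Sigma$.

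Let $G=G_0\setminus\bigcup_iB_i$. Take $x\in G$ and $r,y_0,X$ as in (4.1). The field $(1-\sum_i\xi_i)X$ vanishes on $M\cap\{u\le\frac14\}$. If $\xi_iX\ne0$, then $r_i\le|x-y_i|<r+r_i/2$, so $\frac12B_i\subset B(x,3r)$. Let $\lambda_i$ be normalized Lebesgue measure on $\frac12B_i$. Lemma 5.1 with $w=1$ gives
$$|F(\xi_iX)|\le Cw_i\operatorname{Lip}X\,(r_i+|y_i-y_0|)\le Cw_i\operatorname{Lip}X\int|y-y_0|\,d\lambda_i .$$
Thus (4.1) holds with
$$\lambda=C|H|\,\chi_{\{u>1/4\}\cap\bigcup_kB(x_k,2)}\,\mu+C\sum_iw_i\lambda_i .$$
Use Proposition 4.1, estimate (6.4), and the inequality $|H|\le\tau+C_\tau|H|^{\sigma/\alpha}$:
$$\mu(G_0)\le\mu(G)+2\sum_iw_i\le C_\tau\mathcal E+C\tau K+C\tau^\sigma\mathcal A .$$
For small $\tau$ this is (6.2). ∎

**Truncation.** Let $E$ be bounded. Replacing $u$ by $|u|$, assume $u\ge0$. For $k\in\mathbb Z$ put
$$u_k=\min\{(u-2^k)_+,2^k\},\qquad\mu_k=\mu\{u>2^k\}.$$
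We have $\sum_ku_k=u$ and $\sum_k|u_k(x)-u_k(y)|=|u(x)-u(y)|$. Hence $\sum_k\mathcal E(u_k)\le\mathcal E(u)$.

Suppose $\mu_k>0$, and define $R$ by $\theta R^n=2\mu_k$. If $u(x)>2^{k+1}$ and $\varrho(x)>R$, then $u_k$ vanishes on a subset of $B(x,LR)$ of measure at least $\mu_k$. For such $x$,
$$\int_M\frac{|u_k(x)-u_k(y)|^p}{|x-y|^{n+\sigma}}\,d\mu(y)\ge c\,2^{kp}R^{-\sigma}.$$
The points with $u>2^{k+1}$ and $\varrho\le R$ are controlled by Proposition 6.1 applied to $u_k$. Together these give
$$2^{kp}\mu_{k+1}\le C\mu_k^{\sigma/n}\mathcal E(u_k).$$
Let $S=\sum_k2^{kp^*}\mu_k$, which is finite and comparable to $\|u\|_{p^*}^{p^*}$. Since $p^*-p=p^*\sigma/n$, the last inequality gives $2^{(k+1)p^*}\mu_{k+1}\le CS^{\sigma/n}\mathcal E(u_k)$. Summing over $k$ yields $S^{1-\sigma/n}\le C\mathcal E(u)$, which is (MS).

**Exhaustion.** Let $E$ be unbounded. We may assume that $u\neq0$ and $\mathcal E(u)<\infty$. Then $\int_M(1+|y|)^{-n-\sigma}d\mu<\infty$.

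By Sard's theorem, $\partial B(0,R)$ is transversal to $M$ for almost every $R$. Rounding the corner of $E\cap B(0,R)$ gives a bounded smooth set $E_R$ that agrees with $E$ in $B(0,R-1)$. We can arrange that the rest of $\partial E_R$ has area at most $CR^n+C\mu\{R-1\le|y|\le R+1\}$. Its contribution to the seminorm of $u$, extended by zero, then tends to $0$ as $R\to\infty$. On the support of $u$ the curvature changes by $O(R^{-\alpha})$. Apply (MS) on $\partial E_R$ and let $R\to\infty$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

If $\sigma\ge\alpha\ge n/d$, apply Theorem 1 with $s=\alpha$, $p=\sigma/\alpha$ and $u=1$. It remains to disprove (AF) in the other cases. Put $q=\sigma/\alpha$.

### 7.1. Failure for $\alpha<n/(n+1)$ and every $\sigma<n$

As in [CN] and [JP], we use concentric spheres. In [JP] the fractional perimeter is maximized inside a fixed ball, so all the curvature sits on one sphere. We use a confining potential instead, which spreads the curvature out.

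For $\mathbf r\in[0,\infty)^N$, let $E(\mathbf r)$ be the set of points that lie in an odd number of the balls $B(0,r_i)$. With $b=2d/\alpha$, put
$$\mathcal J(\mathbf r)=P_\alpha(E(\mathbf r))-N^{\alpha-1}\sum_ir_i^b .$$
We use the subadditivity $P_\alpha(A\triangle A')\le P_\alpha(A)+P_\alpha(A')$ and the standard bound $P_\alpha(A)\le C|A|^{1-\alpha}\operatorname{Per}(A)^\alpha$ (see [JP]). They show that $\mathcal J$ is continuous and tends to $-\infty$ at infinity.

Take a maximizer. Its positive radii are distinct, since replacing two equal positive radii by $0$ would increase $\mathcal J$. So $E=E(\mathbf r)$ is a bounded smooth open set, up to a null set.

Let $N_k$ be the number of radii in $(2^{k-1},2^k]$. The set formed from these radii alone has fractional perimeter at most $C2^{k(d-\alpha)}N_k^\alpha$. Replacing these radii by $0$ cannot increase $\mathcal J$. So, when $N_k\neq0$,
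$$N^{\alpha-1}2^{k(b-d)}\le C2^{-k\alpha}N_k^{\alpha-1}.\tag{7.1}$$
In particular $N_k\le CN\min\{1,2^{-kd/\alpha}\}$. Therefore
$$2^{k(d-\alpha)}N_k^\alpha\le C2^{-\alpha|k|}N^\alpha,\qquad2^{kn}N_k\le C2^{-|k|}N .\tag{7.2}$$

*Area.* Consider the competitor $r_i=a(1+i/N)$. Each point with $a<|x|<2a$ has volume at least $c(a/N)^d$ of the opposite phase within distance $3a/N$. So the competitor has $P_\alpha\ge ca^{d-\alpha}N^\alpha$. Fixing $a$ small gives $\max\mathcal J\ge cN^\alpha$. Hence
$$cN^\alpha\le P_\alpha(E)\le C\sum_k2^{k(d-\alpha)}N_k^\alpha.$$
By (7.2), $N_k\ge cN$ for some $|k|\le C$. Thus $\mu(M)\ge cN$.

*Curvature.* Varying one positive radius shows that $|H|=cN^{\alpha-1}r_i^{b-d}$ on the corresponding sphere. By (7.1), this is at most $C2^{-k\alpha}N_k^{\alpha-1}$ when $r_i\in(2^{k-1},2^k]$. Put $\kappa=q(1-\alpha-\alpha/n)$, which is positive because $\alpha<n/(n+1)$. Then
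$$\frac1{N^{1-\sigma/n}}\int_M|H|^q\,d\mu\le C\sum_{N_k\ne0}\Big(\frac{2^{kn}N_k}N\Big)^{1-\sigma/n}N_k^{-\kappa}.$$
For fixed $k$ the term tends to $0$ as $N\to\infty$, as one sees by distinguishing $N_k\le\sqrt N$ from $N_k>\sqrt N$. By (7.2) and dominated convergence, the sum tends to $0$. So (AF) fails.

### 7.2. Failure for $\sigma<\alpha$

Now $q<1$. We corrugate the unit sphere so that its curvature concentrates on a small set.

Let $\gamma\ge0$ be smooth and $1$-periodic with mean $1$. Let $w$ be a smooth periodic solution of
$$-\frac\alpha2\int_{\mathbb R^n}\frac{w(t+\xi_1)+w(t-\xi_1)-2w(t)}{|\xi|^{d+\alpha}}\,d\xi=\gamma(t)-1 .$$
It exists because the operator has Fourier multiplier $c|k|^{1+\alpha}$. Let $H_0$ be the curvature of the unit ball, and let $\chi\in C_c^\infty(S^n\setminus\{\pm e_1\})$ with $0\le\chi\le1$. Define
$$R(\omega)=1+\varepsilon^{1+\alpha}H_0\,\chi(\omega)(1-\omega_1^2)^{-(1+\alpha)/2}\,w(\omega_1/\varepsilon),\qquad E_\varepsilon=\{t\omega:0\le t<R(\omega)\}.$$
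We claim that, uniformly in $\omega\in S^n$ as $\varepsilon\to0$,
$$H(R(\omega)\omega)=H_0\big(1-\chi(\omega)+\chi(\omega)\gamma(\omega_1/\varepsilon)\big)+o(1).\tag{7.3}$$

Fix $\omega$ and write $R=R(\omega)$. For $\omega'=\exp_\omega\xi$ put $h=|\omega'-\omega|$ and $s_\pm=R(\exp_\omega(\pm\xi))-R$. Compare $E_\varepsilon$ with $B(0,R)$ in polar coordinates, and symmetrize in $\xi$:
$$H=H_0R^{-\alpha}-\frac\alpha2\int_{S^n}\big[\Gamma(s_+,h)+\Gamma(s_-,h)\big]d\omega',\qquad\Gamma(s,h)=\int_0^s\frac{(R+t)^n\,dt}{(t^2+R(R+t)h^2)^{(d+\alpha)/2}} .$$
We have
$$|s_\pm|\le C\min\{\varepsilon^\alpha h,\varepsilon^{1+\alpha}\},\qquad|s_++s_-|\le C\min\{\varepsilon^{\alpha-1}h^2,\varepsilon^{1+\alpha}\}.$$
In this range $\partial_s\Gamma=(1+o(1))h^{-d-\alpha}$ and $|\Gamma(s,h)+\Gamma(-s,h)|\le Cs^2h^{-d-\alpha}$. Moreover, $\int|s_++s_-|h^{-d-\alpha}d\omega'\le C$ and $\int s_-^2h^{-d-\alpha}d\omega'\le C\varepsilon^{2\alpha}$. Hence
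$$H=H_0-\frac\alpha2\int_{S^n}\frac{s_++s_-}{h^{d+\alpha}}\,d\omega'+o(1).$$
Substitute $\xi=\varepsilon\xi'$. The new integrand is bounded by $C\min\{|\xi'|^2,1\}|\xi'|^{-d-\alpha}$. For bounded $\xi'$, the argument of $w$ is $\omega_1/\varepsilon\pm\nabla_{S^n}\omega_1\cdot\xi'+O(\varepsilon)$. Since $|\nabla_{S^n}\omega_1|^2=1-\omega_1^2$, the equation for $w$ gives (7.3).

As $R\to1$ in $C^1$, the area of $\partial E_\varepsilon$ tends to that of $S^n$. By (7.3),
$$\limsup_{\varepsilon\to0}\int_{\partial E_\varepsilon}|H|^q\,d\mu\le C\,\mathcal H^n\{\chi<1\}+C\int_0^1\gamma^q\,dt .$$
The first term is arbitrarily small for suitable $\chi$. Since $q<1$, so is the second when $\gamma$ is supported in a short interval of each period. So (AF) fails, and Theorem 2 is proved. ∎
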